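\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbf M}
\newcommand{\W}{\mathbf W}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[A sharp conformal bound for the least area]{A sharp conformal bound for minimal surfaces with least area}
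\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every metric on the three-sphere which is conformal to the round one has an embedded minimal surface of area at most $(16/\pi)^{1/3}\vol^{2/3}$, and that only round metrics are extremal. No curvature condition is imposed. The same bound holds, and is again sharp, for free boundary minimal surfaces in compact three-manifolds which embed conformally in the sphere, with no convexity of the boundary. The proof introduces a min-max invariant which is continuous in the metric and whose critical hypersurfaces are generically connected.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^{n+1},g)$ be a compact connected Riemannian manifold, possibly with boundary, where $2\le n\le6$. By a \emph{free boundary minimal hypersurface} (FBMH) we mean a compact smooth embedded hypersurface with zero mean curvature whose boundary lies in $\partial M$ and meets it at a right angle. It may be closed, and its interior may touch $\partial M$. Such hypersurfaces exist by the min-max theory of Almgren, Pitts \cite{Pi} and Schoen--Simon \cite{SS} if $M$ is closed, and by that of Li--Zhou \cite{LZ} in general. Mazet--Rosenberg \cite{MR} and Guang--Wang--Zhou \cite{GWZ} showed, for orientable $M$ and with non-orientable hypersurfaces counted twice, that there is one of least area. In \cite{GWZ} it is interpreted as the ground state of Gromov's volume spectrum \cite{Gr}.

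Once a ground state exists, one wants to know how large it can be. For the Laplacian, Hersch \cite{He} and El Soufi--Ilias \cite{EI} proved that the round sphere has the largest first eigenvalue among conformal metrics of the same volume. For area, Guth \cite{Gu} bounded the width of a Euclidean domain by its volume. Glynn-Adey--Liokumovich \cite{GL} did the same in each conformal class, with a constant which is not sharp.

\begin{question}\label{Q}
Among conformal metrics of the same volume, does the round sphere maximize the least area of a minimal hypersurface?
\end{question}

For closed geodesics on $S^2$ the answer is no, because of the Calabi--Croke sphere \cite{Cr}. We show that on $S^3$ the answer is yes.

\begin{theorem}\label{thm:main}
Let $g$ be a smooth metric on $S^3$ which is conformal to the round metric. Then $(S^3,g)$ contains a closed connected embedded minimal surface $\Sigma$ of Morse index at most one with
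\begin{equation}\label{eq:main}
\area(\Sigma)\le\Big(\frac{16}{\pi}\Big)^{1/3}\vol(S^3,g)^{2/3}.
\end{equation}
Unless $g$ has constant curvature, $\Sigma$ can be chosen so that the inequality is strict.
\end{theorem}

In the unit sphere the least area is $4\pi$ and the volume is $2\pi^2$, so equality holds. For manifolds with boundary we obtain the following.

\begin{theorem}\label{thm:boundary}
Let $(M^3,g)$ be a compact connected manifold with nonempty boundary which embeds conformally in the round $S^3$. Then $M$ contains a free boundary minimal surface $\Sigma$ with
\[
\area(\Sigma)\le\Big(\frac{16}{\pi}\Big)^{1/3}\vol(M,g)^{2/3}.
\]
No smaller constant works for all such $M$.
\end{theorem}

This applies to every smooth compact domain in $\R^3$, $\mathbb H^3$ or $S^3$, with any conformal factor. The method also gives an explicit bound in other conformal classes. Write $R$ for the scalar curvature, and let
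\[
Y(M,[g])=\inf_{g'\in[g]}\ \vol(M,g')^{-1/3}\int_MR_{g'}\,dv_{g'}
\]
be the Yamabe constant of a closed three-manifold.

\begin{theorem}\label{thm:yamabe}
Let $(M^3,g)$ be closed and connected, with $H_2(M;\Z_2)=0$ and $Y(M,[g])>0$. Then $M$ contains a closed connected embedded minimal surface $\Sigma$ of index at most one with
\[
\area(\Sigma)\le\frac{32\pi}{Y(M,[g])}\,\vol(M,g)^{2/3}.
\]
\end{theorem}

\begin{remark}
If the metric in Theorem \ref{thm:main} has no stable minimal surface, then the least area equals the Almgren--Pitts width \cite{MR}, and so \eqref{eq:main} bounds the width. We do not prove that bound for the width of an arbitrary conformal metric. Nor do we answer Question \ref{Q} in higher dimensions.
\end{remark}

The closest earlier result is due to Ambrozio--Montezuma \cite{AM}. They proved \eqref{eq:main} for the Simon--Smith width when $g$ has \emph{positive Ricci curvature}. They follow the width along the Yamabe flow, as Marques--Neves \cite{MN12} had followed it along the Ricci flow. We take the use of the Yamabe flow from them.

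The difficulty without a curvature assumption is the following. Under the flow $\partial_tg=-Rg$, a surface loses area at the rate $\int_\Sigma R$. For a connected minimal surface of index one in the round conformal class, this rate is at most $24\pi$, which is exactly what \eqref{eq:main} requires. But a min-max surface may also contain any number of stable spheres, and each can add $8\pi$ to the rate. So the width may fall too fast. One cannot follow the least area instead, since it jumps down when a small minimal surface is born. We need a quantity which is continuous like the width, but which does not add up separate components.

To construct it, regard the sets of finite perimeter as a group under symmetric difference. Below the width, one can distinguish a set from its complement by a continuous $\Z_2$-valued function. We require this function to be \emph{additive} as well, and call the largest level at which this is possible the \emph{additive width} $\W$. Additivity lets us treat the components of a hypersurface one at a time. If $M$ is closed with $H_n(M;\Z_2)=0$ and its stable minimal hypersurfaces are nondegenerate, then $\W$ is the area of one connected minimal hypersurface of index at most one, or the total area of two connected stable ones. These hypersurfaces also control the derivative of $\W$ (Theorem \ref{thm:variation}). This part of the paper works for $2\le n\le6$.

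The definition is related in spirit to the tangles of Robertson--Seymour \cite{RS} and to the maps to graphs of Liokumovich--Maximo \cite{LM}. Deforming in two disjoint open sets is Pitts' device \cite{Pi}. The deformations near stable and unstable hypersurfaces follow Marques--Neves \cite{MN16}, and differentiating a width along a generic family of metrics follows Marques--Neves--Song \cite{MNS}.

Section \ref{sec:prelim} collects the results we quote and proves two lemmas on minimal hypersurfaces. Section \ref{sec:width} defines the additive width. In Section \ref{sec:minmax} we show that it bounds the least area in every compact manifold. Section \ref{sec:connected} contains the connectedness statement and the variation formula. The three theorems are proved in Section \ref{sec:proof}, and an interpolation lemma is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

Throughout, $M^{n+1}$ is compact and connected, $2\le n\le6$, and metrics are smooth. If $M$ is closed and $H_n(M;\Z_2)=0$, then $M$ is orientable, and every closed connected embedded hypersurface separates $M$ and is two-sided.

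\subsection{The Morse Index}
Let $\Sigma$ be a closed minimal hypersurface with unit normal $\nu$ and second fundamental form $A$. Its index is the number of negative eigenvalues of
\[
Q(\phi,\phi)=\int_\Sigma|\nabla\phi|^2-\big(\Ric(\nu,\nu)+|A|^2\big)\phi^2 .
\]
It is \emph{stable} if the first eigenvalue is nonnegative, and \emph{strictly stable} if the first eigenvalue is positive.

\begin{lemma}\label{lem:scalar}
Let $\Sigma$ be a closed connected orientable two-sided minimal surface in $(M^3,g)$.
\begin{enumerate}
\item If $\Sigma$ is stable, then $\int_\Sigma R\le8\pi$.
\item If $\Sigma$ has index one, then $\int_\Sigma R\le32\pi$.
\item If $\Sigma$ has index one and $(M,g)$ is conformal to the round sphere, then $\int_\Sigma R\le24\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be the genus and $K$ the Gauss curvature. The Gauss equation reads
\[
\Ric(\nu,\nu)+|A|^2=\tfrac12R-K+\tfrac12|A|^2.
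\]
Taking $\phi=1$ gives (1).

Suppose that the index is one. There is a nonconstant holomorphic map $\Phi:\Sigma\to S^2$ of degree $d\le\lfloor(\gamma+3)/2\rfloor$ \cite{GH}. After composing with a M\"obius transformation, its components are orthogonal to the first eigenfunction of $Q$ \cite{He,LY}. Hence $\sum_iQ(\Phi_i,\Phi_i)\ge0$. Since $\int|\nabla\Phi|^2=8\pi d$, this says
\begin{equation}\label{eq:hersch}
\int_\Sigma R\le16\pi d+8\pi(1-\gamma)-\int_\Sigma|A|^2\le32\pi-\int_\Sigma|A|^2 .
\end{equation}
This proves (2). If $\gamma=0$, then $d=1$ and the first inequality gives (3).

In general $\int|A|^2=\int|A^\circ|^2$, where $A^\circ$ is the trace-free part, and the latter integral is conformally invariant. Compute it in the round metric, where $\Sigma$ has some averaged mean curvature $\bar H$. By the Gauss equation and Willmore's inequality $\int(1+\bar H^2)\ge4\pi$,
\[
\int_\Sigma|A^\circ|^2=2\int_\Sigma(1+\bar H^2)-8\pi(1-\gamma)\ge8\pi\gamma .
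\]
So \eqref{eq:hersch} gives (3) for $\gamma\ge1$ too.
\end{proof}

We use two compactness theorems.
\begin{itemize}
\item Connected, properly embedded, two-sided stable FBMHs of bounded area subconverge smoothly, possibly with multiplicity, to a FBMH \cite{SS,GLZ}. In the closed case the metrics may vary in a smoothly convergent sequence. If the limit is two-sided, then it is stable and the multiplicity is one.
\item In a closed manifold with smoothly convergent metrics, connected embedded minimal hypersurfaces of bounded area and index at most one subconverge as varifolds to a multiple of a connected embedded minimal hypersurface of index at most one \cite{Sh}.
\end{itemize}

\subsection{Geometric Measure Theory}\label{sub:gmt}
See \cite{Ma} for sets of finite perimeter. Let $\mathcal C$ be the group of such subsets of $M$, modulo null sets, under the symmetric difference $E+F$. Thus $M+E$ is the complement of $E$. Convergence in $\mathcal C$ refers to the $L^1$ distance $\vol(E+F)$.

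Let $|\partial E|$ be the varifold of the reduced boundary of $E$ in the interior of $M$. Its weight is $\|\partial E\|$ and its mass is $P(E)$. The mass of a general varifold $V$ is written $\M(V)$. Up to a null set, the reduced boundary of $E+F$ is the symmetric difference of those of $E$ and $F$. In particular $P(E+F)\le P(E)+P(F)$. The sets $\{P\le L\}$ are compact. If $E_j\to E$ and $P(E_j)\to P(E)$, then $|\partial E_j|\to|\partial E|$ by Reshetnyak's theorem.

We call $E$ \emph{locally minimizing} if $P(F)\ge P(E)$ whenever $\vol(E+F)$ is small enough. By interior regularity and \cite{Gru}, such a set is $\emptyset$ or $M$, or else it is bounded by a smooth, properly embedded, two-sided, stable FBMH, which may be disconnected.

A varifold is \emph{stationary} if its first variation vanishes on vector fields tangent to $\partial M$. By the monotonicity formula (see \cite{GLZ} at the boundary), its weight then has no atoms.

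We say that $V$ \emph{can be lowered} in a relatively open set $U$ if there is $\epsilon>0$ with the following property. For every $E$ with $|\partial E|$ close enough to $V$ and every $\delta>0$, there are sets $D_0=\emptyset,D_1,\dots,D_k$ such that
\begin{equation}\label{eq:lower}
\begin{gathered}
\spt\|\partial D_i\|\subset U,\qquad \vol(D_i+D_{i+1})\le\delta,\\
P(E+D_i)\le P(E)+\delta,\qquad P(E+D_k)\le P(E)-\epsilon .
\end{gathered}
\end{equation}
If $V$ is not $\Z_2$-almost minimizing in $U$ in the sense of \cite{Pi,LZ}, then it can be lowered in $U$. This is the negation of the definition, with the sequence of cycles lifted to sets by Almgren's isoperimetric lemma.

\begin{theorem}[\cite{Pi,SS,LZ}; see \cite{MN17,GLWZ} for $\Z_2$ coefficients]\label{thm:regularity}
Let $V$ be stationary, and almost minimizing in all sufficiently small annuli about each point of $M$. Then $V$ is a finite sum of connected FBMHs with positive integer multiplicities. If $M$ is closed, they are disjoint.
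\end{theorem}

\subsection{Generic Paths of Metrics}
A metric on a closed manifold is \emph{$L$-regular} if each closed connected embedded stable minimal hypersurface of area at most $L$ is strictly stable.

\begin{lemma}\label{lem:generic}
Let $M$ be closed with $H_n(M;\Z_2)=0$. Let $\{g_t\}_{t\in[0,T]}$ be a smooth family of metrics, and let $L>0$. There are smooth functions $h$ on $M$, arbitrarily small in $C^\infty$, such that $e^{2h}g_t$ is $L$-regular for almost every $t$.
\end{lemma}

\begin{proof}
Extend the family smoothly to a slightly larger interval. Let $\mathcal K$ be the set of pairs $(t,\Gamma)$, $t\in[0,T]$, where $\Gamma$ is a connected embedded $g_t$-minimal hypersurface of area at most $L$ with first eigenvalue zero. This set is compact in the smooth topology. So there are smooth functions $h_1,\dots,h_N$ such that, for each $(t,\Gamma)\in\mathcal K$, some $\partial_\nu h_i$ has no zero on $\Gamma$. For $p\in\R^N$ put $g_{t,p}=e^{2\sum p_ih_i}g_t$.

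Fix $(t_0,\Gamma)\in\mathcal K$. Consider the map sending $(t,p,u)\in\R\times\R^N\times C^{2,\alpha}(\Gamma)$ to the $g_{t,p}$-mean curvature of the graph of $u$, an element of $C^\alpha(\Gamma)$. At $(t_0,0,0)$ its $u$-derivative is the Jacobi operator, whose cokernel is spanned by a positive function. Its $p_i$-derivative is $n\,\partial_\nu h_i$. The map is therefore a submersion there, and its zero set is locally a smooth manifold of dimension $N+1$. A point of this manifold whose graph has a nontrivial Jacobi field is a critical point of the projection to $(t,p)$.

By compactness, for small $|p|$, finitely many of these manifolds contain all connected $g_{t,p}$-minimal hypersurfaces of area at most $L$ with first eigenvalue zero. By Sard's theorem, $g_{t,p}$ is $L$-regular for almost every $(t,p)$ with $|p|$ small. Now apply Fubini's theorem.
\end{proof}

\section{The additive width}\label{sec:width}

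\begin{definition}\label{def:character}
Let $\Lambda>0$. A \emph{$\Lambda$-character} is a function $\tau:\{E\in\mathcal C:P(E)<\Lambda\}\to\Z_2$ such that
\begin{enumerate}
\item $\tau(M)=1$;
\item $\tau(E)=0$ whenever $P(E)+\vol(E)$ is small enough;
\item $\tau(E+F)=\tau(E)+\tau(F)$ whenever $P(E)+P(F)<\Lambda$.
\end{enumerate}
The \emph{additive width} $\W(M,g)$ is the supremum of the $\Lambda$ for which a $\Lambda$-character exists.
\end{definition}

By induction, (3) holds for any finite sum whose terms have total perimeter less than $\Lambda$. Characters are automatically continuous.

\begin{lemma}\label{lem:continuity}
For every $\eta>0$ there is $\rho=\rho(M,g,\eta)>0$ such that every $\Lambda$-character satisfies
\[
\tau(E)=\tau(F)\quad\text{if}\quad P(E),P(F)\le\Lambda-\eta\ \text{ and }\ \vol(E+F)<\rho .
\]
In particular, $\tau$ is constant along every continuous path in $\mathcal C$ on which $\sup P<\Lambda$.
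\end{lemma}

\begin{proof}
Let $\delta=\eta/3$, and take $\rho$ and the chain $E=E_0,\dots,E_k=F$ from Lemma \ref{lem:interpolation}. Put $D=E_i+E_{i+1}$. Since $P(E_i)+P(D)\le\Lambda-\eta+2\delta<\Lambda$, it suffices to show that $\tau(D)=0$.

The set $D$ lies in a coordinate box, all of whose sub-boxes have perimeter at most $\delta/4$. If a sub-box $B$ is cut into halves $B'$ and $B''$, then
\[
P(D\cap B')+P(D\cap B'')\le P(D)+\delta/2<\eta\le\Lambda .
\]
So $\tau(D\cap B)=\tau(D\cap B')+\tau(D\cap B'')$. Repeating this, we write $\tau(D)$ as a sum of terms $\tau(D\cap B)$ over arbitrarily small boxes. Since $\|\partial D\|$ has no atoms, all these terms eventually vanish by Definition \ref{def:character}(2).
\end{proof}

\begin{proposition}\label{prop:basic}
The additive width has the following properties.
\begin{enumerate}
\item $0<\W(M,g)<\infty$, and a $\W(M,g)$-character exists.
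\item If $g\le\lambda^2g'$, then $\W(M,g)\le\lambda^n\W(M,g')$. Hence $\W$ is locally Lipschitz along smooth families of metrics.
\item If $M$ is a smooth compact domain in $(N,g)$, then $\W(M,g)\le\W(N,g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $\Lambda$, the isoperimetric inequality puts every set with $P<\Lambda$ at distance less than $\vol(M)/4$ from $\emptyset$ or from $M$. Assigning $0$ in the first case and $1$ in the second defines a $\Lambda$-character. There is a continuous path of bounded perimeter from $\emptyset$ to $M$, so $\W<\infty$ by Lemma \ref{lem:continuity}.

Take $\Lambda_j$-characters with $\Lambda_j\to\W$, and form their pointwise limit along a free ultrafilter. Conditions (1) and (3) of Definition \ref{def:character} pass to the limit. So does condition (2), because $\rho$ in Lemma \ref{lem:continuity} does not depend on the character.

If $g\le\lambda^2g'$, then a $\Lambda$-character for $g$ restricts to a $\lambda^{-n}\Lambda$-character for $g'$. Finally, if $\tau$ is a $\Lambda$-character on $M\subset N$, then $E\mapsto\tau(E\cap M)$ is one on $N$.
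\end{proof}

\section{Min-max theory for the additive width}\label{sec:minmax}

In this section and the next, we fix $g$, put $c=\W(M,g)$, and fix a $c$-character $\tau$. We look for the obstructions to extending $\tau$ beyond the level $c$.

\subsection{Critical and Exceptional Pairs}
Identify $E\in\mathcal C$ with the pair $(E,|\partial E|)$. Let $\X$ be the closure of these pairs in the product of $\mathcal C$ with the space of $n$-varifolds. Every $(E,V)\in\X$ satisfies $\|\partial E\|\le\|V\|$. Its \emph{mass} is $\M(V)$. The mass is continuous on $\X$, and its sublevel sets $\X_{\le L}$ are compact and metrizable. We define $\X_{<L}$ and $\X_{=L}$ in the same way.

For $i\in\Z_2$, let $\X_i$ be the closure in $\X$ of $\{E:P(E)<c,\ \tau(E)=i\}$. By Lemma \ref{lem:continuity}, each point of $\X_{<c}$ lies in exactly one of $\X_0$ and $\X_1$. Thus $\tau$ extends to a locally constant function on $\X_{<c}$.

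\begin{definition}
A pair in $\X_{=c}$ is \emph{critical} if it lies in both $\X_0$ and $\X_1$. It is \emph{exceptional} if it lies in neither.
\end{definition}

\begin{lemma}\label{lem:exceptional}
If $(E,V)$ is exceptional, then $V=|\partial E|$ and $E$ is locally minimizing.
\end{lemma}

\begin{proof}
By assumption, $(E,V)$ is not a limit of pairs of smaller mass. Diffeomorphisms of $M$ act on $\X$, so $V$ is stationary. In particular $\|V\|$ has no atoms.

Suppose that $x$ lies in the support of $\|V\|-\|\partial E\|$. Take sets $E_j\to(E,V)$ in $\X$, and replace $E_j$ by $E$ inside the ball $B_r(x)$. For almost every $r$, the coarea formula shows that a subsequence of the new sets converges to
\[
\big(E,\ V\llcorner(M\setminus B_r(x))+|\partial E|\llcorner B_r(x)\big).
\]
These pairs have mass less than $c$ and tend to $(E,V)$ as $r\to0$, a contradiction. So $P(E)=c$, and $V=|\partial E|$ by Reshetnyak's theorem.

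If there were $F_j\to E$ with $P(F_j)<c$, then $P(F_j)\to c$ by lower semicontinuity. Then $F_j\to(E,V)$ in $\X$, which is again a contradiction.
\end{proof}

\begin{proposition}\label{prop:critical}
If $(E,V)$ is critical, then $V$ is a sum of FBMHs with positive integer multiplicities.
\end{proposition}

\begin{proof}
Choose sets such that
\begin{equation}\label{eq:two}
E_j,F_j\to(E,V)\text{ in }\X,\qquad P(E_j),P(F_j)<c,\qquad\tau(E_j)\ne\tau(F_j).
\end{equation}

\emph{Step 1: $V$ is stationary.} Otherwise there are a flow $\varphi_s$ of $M$ and constants $r,\kappa>0$ such that, for large $j$, the perimeters of $\varphi_s(E_j)$ and $\varphi_s(F_j)$ have derivative at most $-\kappa$ on $[0,r]$. At $s=r$ both perimeters are below $c-\kappa r$, and the distance between the two sets tends to zero. Lemma \ref{lem:continuity} gives
\[
\tau(E_j)=\tau(\varphi_r(E_j))=\tau(\varphi_r(F_j))=\tau(F_j)
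\]
for large $j$. This contradicts \eqref{eq:two}.

\emph{Step 2: $V$ cannot be lowered in each of two open sets $U,U'$ with disjoint closures.} Suppose that it can, with the constant $\epsilon$. Let $O=\{\dist(\cdot,U)<r\}$, where $0<r<\dist(U,U')$. Let $H_j$ equal $E_j$ in $O$ and $F_j$ outside $O$. For almost every $r$ we have $\|V\|(\partial O)=0$, and the area of the slice of $E_j+F_j$ by $\partial O$ tends to zero along a subsequence. Fix such an $r$ and pass to that subsequence. Then $H_j\to E$ and $P(H_j)\to c$.

Fix a large $j$, and then a $\delta>0$ which is small depending on $j$. Take $D_0,\dots,D_k$ as in \eqref{eq:lower} for $E_j$ and $U$. Take $D'_0,\dots,D'_l$ in the same way for $F_j$ and $U'$. Since $H_j=E_j$ in $U$ and $H_j=F_j$ in $U'$,
\[
P(H_j+D_i+D'_m)=P(H_j)+\big[P(E_j+D_i)-P(E_j)\big]+\big[P(F_j+D'_m)-P(F_j)\big].
\]
This is at most $c-\epsilon/2$ when $i=k$ or $m=l$. Lemma \ref{lem:continuity} now gives
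\[
\tau(E_j)=\tau(E_j+D_k)=\tau(H_j+D_k)=\tau(H_j+D_k+D'_l).
\]
The first equality uses the chain $E_j+D_i$, with $\delta$ small in terms of $c-P(E_j)$. The second uses $\vol(E_j+H_j)\to0$ at the fixed level $c-\epsilon/2$. The third uses the chain $H_j+D_k+D'_m$. By symmetry the last term also equals $\tau(F_j)$, which contradicts \eqref{eq:two}.

Suppose that $V$ failed to be almost minimizing in arbitrarily small annuli about some point. We could then choose two of these annuli with disjoint closures, which Step 2 forbids. So Theorem \ref{thm:regularity} applies.
\end{proof}

\subsection{Extension of Characters}

\begin{lemma}\label{lem:extension}
Let $K\subset\X_{=c}$ be compact. Suppose that $K$ contains no critical pair and only finitely many exceptional pairs. Then $\tau$ extends to a locally constant function $\tilde\tau$ on an open set $\mathcal N\supset\X_{<c}\cup K$. The values of $\tilde\tau$ at the exceptional pairs of $K$ may be prescribed freely.
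\end{lemma}

\begin{proof}
Let $K_i$ be the union of $K\cap\X_i$ and the exceptional pairs of $K$ with prescribed value $i$. Then $K_0$ and $K_1$ are disjoint compact sets with union $K$, and $K_i\cap\X_{1-i}=\emptyset$. Choose disjoint open neighborhoods $\mathcal N_i$ of $K_i$ with $\mathcal N_i\cap\X_{1-i}=\emptyset$. Put $\tilde\tau=i$ on $\mathcal N_i$ and $\mathcal N=\X_{<c}\cup\mathcal N_0\cup\mathcal N_1$.
\end{proof}

Let $g'$ be another metric, with perimeter $P'$. Let $\M'(V)$ be the integral, with respect to $V$, of the ratio of the area elements of $g'$ and $g$ on $n$-planes. Then $\M'$ is continuous and $\M'(|\partial E|)=P'(E)$.

\begin{lemma}\label{lem:failure}
Let $\Lambda>0$. Let $\tilde\tau$ be locally constant on $\{(E,V)\in\X:\M'(V)\le\Lambda\}$ and equal to $\tau$ wherever both are defined.
\begin{enumerate}
\item For each $L<\Lambda$, the function $\tilde\tau$ is locally constant on $\{P'\le L\}\subset\mathcal C$ in the $L^1$ topology.
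\item Suppose that $\tilde\tau$ is not a $\Lambda$-character for $g'$. Then, among all $E,F$ with
\[
P'(E)+P'(F)<\Lambda,\qquad\tilde\tau(E+F)\ne\tilde\tau(E)+\tilde\tau(F),
\]
there are two which minimize $P'(E)+P'(F)$. Both are locally minimizing for $g'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The domain of $\tilde\tau$ is compact, so $\tilde\tau$ is uniformly continuous. Two sets $E,F$ are close in $\X$ when $P(E+F)+\vol(E+F)$ is small. Hence $\tilde\tau$ is constant along the chains of Lemma \ref{lem:interpolation} for $g'$, once $\delta<\Lambda-L$ is small enough. This proves (1).

Conditions (1) and (2) of Definition \ref{def:character} are inherited from $\tau$, so only additivity can fail. By part (1), for each $L<\Lambda$ the failures of additivity form an open and closed subset of the compact set $\{(E,F):P'(E)+P'(F)\le L\}$. So a minimizing failure exists. If $E$ or $F$ were not locally minimizing, there would be a nearby failure of smaller total perimeter.
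\end{proof}

\subsection{Existence of Minimal Hypersurfaces}

\begin{theorem}\label{thm:existence}
Every compact connected $(M^{n+1},g)$ with $2\le n\le6$ contains a FBMH of area at most $\W(M,g)$.
\end{theorem}

\begin{proof}
Suppose not. By Lemma \ref{lem:exceptional} and Proposition \ref{prop:critical}, there are no exceptional or critical pairs. Apply Lemma \ref{lem:extension} with $K=\X_{=c}$. By compactness, $\tilde\tau$ is defined on $\X_{\le c+\epsilon}$ for some $\epsilon>0$.

By the compactness of stable FBMHs, we may decrease $\epsilon$ so that $\emptyset$ and $M$ are the only locally minimizing sets with $P<c+\epsilon$. Additivity holds for these two sets. So $\tilde\tau$ is a $(c+\epsilon)$-character by Lemma \ref{lem:failure}(2). This contradicts the definition of $c$.
\end{proof}

\section{Connected minimal hypersurfaces and the variation of the width}\label{sec:connected}

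In this section $M$ is closed and $H_n(M;\Z_2)=0$.

\subsection{Deformations Below the Critical Level}
The gap between $P(E_j)$ and $c$ in \eqref{eq:two} may be arbitrarily small. So we need deformations which do not increase the perimeter at all.

\begin{lemma}\label{lem:clear}
Suppose that $E_j\to(E,V)\in\X_{=c}$ and $P(E_j)<c$. Let $U$ be an open neighborhood of $\spt\|V\|$. For large $j$ there are sets $G_j$ such that
\[
G_j\to(E,V),\qquad P(G_j)\le P(E_j),\qquad\tau(G_j)=\tau(E_j),\qquad\spt\|\partial G_j\|\subset U .
\]
\end{lemma}

\begin{proof}
Take an open set $U'$ with $\spt\|V\|\subset U'\subset\subset U$. Let $G_j$ minimize $P$ in the class
\[
\{G:\ G=E_j\text{ in }U',\ \ P(G)\le P(E_j),\ \ \tau(G)=\tau(E_j)\}.
\]
This class is compact by Lemma \ref{lem:continuity}. We have
\begin{equation}\label{eq:small}
\|\partial G_j\|(M\setminus U')\le\|\partial E_j\|(M\setminus U')\to0 .
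\end{equation}
By Lemma \ref{lem:continuity} again, the constraint on $\tau$ is preserved by small changes which decrease the perimeter. So $G_j$ minimizes perimeter in small balls of $M\setminus\overline{U'}$, and its boundary there is a smooth minimal hypersurface. By \eqref{eq:small} and the monotonicity formula, this boundary does not meet $M\setminus U$ for large $j$.

Also $|\partial G_j|\to V$ by \eqref{eq:small}. Any subsequential limit $G$ of $G_j$ agrees with $E$ in $U'$, and both $G$ and $E$ have their boundaries in $\spt\|V\|$. So $P(G+E)=0$, and $G=E$ because $M$ is connected.
\end{proof}

\begin{lemma}\label{lem:stable}
In the situation of Lemma \ref{lem:clear}, suppose that $\Sigma=\spt\|V\|$ is a strictly stable embedded minimal hypersurface, possibly disconnected. Then $P(E)<c$, and $\tau(E_j)=\tau(E)$ for large $j$.
\end{lemma}

\begin{proof}
We construct an area decreasing retraction onto $\Sigma$, as in \cite{MN16}. Let $\phi>0$ be a first eigenfunction on each component. Define $w$ near $\Sigma$ by $w(\exp_x(s\phi(x)\nu(x)))=s$. Put $b=1/|\nabla w|$ and $N=b\nabla w$. Let $H=\dv N$ and $A(e,e)=\langle\nabla_eN,e\rangle$ be the curvatures of the level sets. Strict stability gives $\partial_sH>0$ at $s=0$. So $wH\ge0$ near $\Sigma$.

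Let $S$ be an $n$-plane with unit normal $\cos\theta\,N+\sin\theta\,e$, where $e\perp N$ is a unit vector. Since $\langle\nabla_NN,e\rangle=-\partial_eb/b$, the terms with $\sin\theta\cos\theta$ cancel, and
\[
\dv_S(wbN)=wbH+\sin^2\theta\,\big(1+w\,\partial_Nb-wb\,A(e,e)\big).
\]
This is nonnegative on $U=\{|w|<r\}$ if $r$ is small. Extend $-wbN$ from $U$ to a smooth vector field on $M$, and let $\psi_s$ be its flow. For $s\ge0$, the map $\psi_s$ fixes $\Sigma$, sends $U$ onto $\{|w|<re^{-s}\}$, and does not increase the area of hypersurfaces in $U$.

Take $G_j$ from Lemma \ref{lem:clear}. The set $E$ is a union of components of $M\setminus\Sigma$, so $\psi_s(E)=E$. For large $j$ we have $G_j=E$ outside $U$, since neither set has boundary there and $G_j\to E$. Therefore $\psi_s(G_j)\to E$ as $s\to\infty$, with perimeter at most $P(E_j)<c$. Both claims follow, the second from Lemma \ref{lem:continuity}.
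\end{proof}

\subsection{Connectedness}

\begin{proposition}\label{prop:connected}
Let $g$ be $c$-regular, and let $(E,V)$ be critical. Then $V$ is a connected embedded minimal hypersurface of multiplicity one and index one.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:critical}, $V$ is a sum of disjoint connected minimal hypersurfaces with multiplicities. Let $E_j,F_j$ be as in \eqref{eq:two}, and let $\Sigma$ be a component of $\spt\|V\|$.

\emph{Step 1: there is no other component.} Suppose that there is. By Lemma \ref{lem:clear}, we may assume that the boundaries of $E_j$ and $F_j$ lie in thin tubular neighborhoods of the components, with disjoint closures. Let $U$ be the neighborhood of $\Sigma$. Its complement has two components, and each is adjacent to one end of $U$.

Let $E_j'$ be the set which agrees with $E_j$ in $U$ and has no boundary outside $U$. Put $E_j''=E_j+E_j'$, and split $E=E'+E''$ in the same way. Then
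\[
P(E_j')+P(E_j'')=P(E_j)<c,\qquad E_j'\to E',\qquad E_j''\to E''.
\]
Both $P(E_j')$ and $P(E_j'')$ have limits strictly less than $c$. Additivity and Lemma \ref{lem:continuity} give
\[
\tau(E_j)=\tau(E_j')+\tau(E_j'')=\tau(E')+\tau(E'')
\]
for large $j$. The same holds for $F_j$, which contradicts \eqref{eq:two}. So $V=m|\Sigma|$.

\emph{Step 2: $\Sigma$ is unstable.} Otherwise it is strictly stable, and Lemma \ref{lem:stable} gives $\tau(E_j)=\tau(E)=\tau(F_j)$.

\emph{Step 3: $m=1$ and the index is one.} Let $k\ge1$ be the index. Extend the normal fields given by $k$ orthogonal eigenfunctions with negative eigenvalues to vector fields $Z_1,\dots,Z_k$ on $M$. For $v\in\R^k$, let $\varphi_v$ be the time-one map of $\sum v_iZ_i$. Choose $r>0$ so that $v\mapsto\area(\varphi_v(\Sigma))$ has negative definite Hessian on $\{|v|\le r\}$. This function has a strict maximum at $0$. Let $e_1$ be the first basis vector of $\R^k$.

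The functions $f_j(s)=P(\varphi_{se_1}(E_j))$ converge in $C^2[-r,r]$ to $m\area(\varphi_{se_1}(\Sigma))$. So they are concave for large $j$. Hence $f_j\le f_j(0)<c$ on $[0,r]$ or on $[-r,0]$. Moreover $f_j(\pm r)$ have limits less than $c$. By Lemma \ref{lem:continuity}, for large $j$ the value $\tau(E_j)$ is one of the values $\tau(\varphi_{\pm re_1}(E))$. The same is true of $\tau(F_j)$. Therefore
\begin{equation}\label{eq:sides}
\tau(\varphi_{re_1}(E))\ne\tau(\varphi_{-re_1}(E)).
\end{equation}

The boundary of $E$ is contained in $\Sigma$, so $P(\varphi_v(E))\le\area(\varphi_v(\Sigma))\le c/m$. The last inequality is strict for $v\ne0$. If $m\ge2$, join $-re_1$ to $re_1$ by a segment. If $k\ge2$, join them by a half circle. In either case $\varphi_v(E)$ traces a path with $\sup P<c$, which contradicts \eqref{eq:sides}.
\end{proof}

\subsection{The Variation Formula}
Let $\mathcal L(g)$ be the set of varifolds of mass $c$ which have one of the following forms:
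\begin{itemize}
\item $|\Sigma|$, where $\Sigma$ is a connected embedded minimal hypersurface of index at most one;
\item $|\Gamma_1|+|\Gamma_2|$, where $\Gamma_1,\Gamma_2$ are connected embedded stable minimal hypersurfaces, which may intersect or coincide.
\end{itemize}
Let $g_t$ be a smooth family of metrics with $g_0=g$. Write $P_t$ and $\M_t$ for the perimeter and mass in $g_t$, and put $\dot\M(V)=\frac{d}{dt}\big|_{t=0}\M_t(V)$.

\begin{theorem}\label{thm:variation}
Let $g$ be $(c+1)$-regular, where $c=\W(M,g)$. Let $a\in\R$, and suppose that $\dot\M(V)>-a$ for all $V\in\mathcal L(g)$. Then
\[
\W(M,g_t)\ge c-at\qquad\text{for all small }t>0 .
\]
In particular, $\mathcal L(g)$ is not empty.
\end{theorem}

\begin{proof}
The last statement follows from the first by taking $g_t=g$ and $a=-1$. To prove the first, we construct a $(c-at)$-character for $g_t$. On varifolds of bounded mass we have $\M_t=\M+t\dot\M+O(t^2)$. Hence, if $t_j\downarrow0$ and $V_j\to V$, then
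\begin{equation}\label{eq:limit}
\M(V_j)\ge c,\quad\M_{t_j}(V_j)\le c-at_j\quad\Longrightarrow\quad\M(V)=c,\quad\dot\M(V)\le-a .
\end{equation}

\emph{Step 1: the extension.} Let $K=\{(E,V)\in\X_{=c}:\dot\M(V)\le-a\}$. By Proposition \ref{prop:connected} and the hypothesis, $K$ contains no critical pair.

By compactness and $(c+1)$-regularity, $g$ has finitely many connected stable minimal hypersurfaces of area at most $c+1$. So by Lemma \ref{lem:exceptional} there are finitely many exceptional pairs $(G,|\partial G|)$. If such a pair lies in $K$, then $|\partial G|\notin\mathcal L(g)$, and so $\partial G$ has $k\ge3$ components. Write $G=G_1+\dots+G_k$, where each $G_i$ is bounded by one of these components. Each $P(G_i)$ is less than $c$, and we prescribe
\begin{equation}\label{eq:prescribe}
\tilde\tau(G)=\tau(G_1)+\dots+\tau(G_k).
\end{equation}
Any other such decomposition of $G$ replaces an even number of the $G_i$ by their complements. Since $\tau(M+G_i)=1+\tau(G_i)$, the value \eqref{eq:prescribe} is well defined.

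Let $\tilde\tau$ and $\mathcal N$ be given by Lemma \ref{lem:extension}. By \eqref{eq:limit} and compactness, $\mathcal N$ contains $\{\M_t\le c-at\}$ for small $t>0$. So Lemma \ref{lem:failure} applies with $g'=g_t$ and $\Lambda=c-at$.

\emph{Step 2: sets with stable boundary.} We claim that the following holds for all small $t>0$. Let $G_1,\dots,G_k$ be sets bounded by connected stable minimal hypersurfaces of $g_t$, with $\sum P_t(G_i)<c-at$. Then
\begin{enumerate}
\item[(a)] if $k\le2$, we have $\sum P(G_i)<c$;
\item[(b)] if the $\partial G_i$ are pairwise disjoint, we have $\tilde\tau(\sum G_i)=\sum\tau(G_i)$.
\end{enumerate}
Applied to a single set, (a) shows that the terms $\tau(G_i)$ in (b) are defined.

Suppose that the claim fails along a sequence $t\downarrow0$. Then $\sum P(G_i)\ge c$, because otherwise (a) holds and (b) follows from the additivity of $\tau$. The number $k$ is bounded, by the monotonicity formula. After passing to a subsequence, $k$ is fixed and each $G_i$ converges smoothly to a set $G_i^0$ bounded by a connected strictly stable minimal hypersurface of $g$. By \eqref{eq:limit}, the varifold $V=\sum|\partial G_i^0|$ has mass $c$ and $\dot\M(V)\le-a$. So $V\notin\mathcal L(g)$, and $k\ge3$. This proves (a).

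In case (b), any two of the $\partial G_i^0$ are disjoint or equal, by the maximum principle. They cannot be equal, since by the implicit function theorem there is only one $g_t$-minimal graph near a strictly stable hypersurface. Hence $G^0=\sum G_i^0$ satisfies $|\partial G^0|=V$ and $P(G^0)=c$. The pair $(G^0,V)$ lies in $K$, and it is exceptional by Lemma \ref{lem:stable}. So \eqref{eq:prescribe} holds for $G^0$. Since $\sum G_i\to G^0$ and $G_i\to G_i^0$ in $\X$, statement (b) holds for small $t$ in our sequence. This is a contradiction.

\emph{Step 3: additivity.} Fix a small $t>0$, and suppose that $\tilde\tau$ is not a $(c-at)$-character for $g_t$. Take $E,F$ from Lemma \ref{lem:failure}(2), and put $L=P_t(E)+P_t(F)<c-at$. By minimality, $\tilde\tau$ is additive on every finite sum whose terms have total $g_t$-perimeter less than $L$.

The boundaries of $E$ and $F$ are smooth stable minimal hypersurfaces of $g_t$. Neither is empty: by (b), the relation $\tilde\tau(M+G)=1+\tilde\tau(G)$ holds for $G=E$ and $G=F$. Split along boundary components:
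\[
E=G_1+\dots+G_l,\qquad F=G_{l+1}+\dots+G_k .
\]
By (b), the failure of additivity means that
\begin{equation}\label{eq:bad}
\tilde\tau(G_1+\dots+G_k)\ne\tau(G_1)+\dots+\tau(G_k).
\end{equation}
By (b) again, two of the boundaries meet. Renumber the sets so that these are $\partial G_1$ and $\partial G_2$. By (a),
\begin{equation}\label{eq:pair}
\tilde\tau(G_1+G_2)=\tau(G_1)+\tau(G_2).
\end{equation}

We claim that there are sets $H$, arbitrarily close to $G_1+G_2$ in $L^1$, with
\[
P_t(H)<P_t(G_1)+P_t(G_2).
\]
If $H=G_1+G_2$ does not have this property, then $\partial G_1\ne\partial G_2$, and the boundary of $G_1+G_2$ has support $\partial G_1\cup\partial G_2$. The union of two distinct connected closed hypersurfaces which meet is not an embedded hypersurface. So $G_1+G_2$ is not locally minimizing, and the claim follows.

The sets $H,G_3,\dots,G_k$ have total $g_t$-perimeter less than $L$. Therefore
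\[
\tilde\tau(H+G_3+\dots+G_k)=\tilde\tau(H)+\tau(G_3)+\dots+\tau(G_k).
\]
By Lemma \ref{lem:failure}(1), if $H$ is close enough to $G_1+G_2$, we may replace it by $G_1+G_2$ on both sides. Together with \eqref{eq:pair}, this contradicts \eqref{eq:bad}.
\end{proof}

\begin{corollary}\label{cor:index}
Let $M$ be closed with $H_n(M;\Z_2)=0$. Every metric $g$ on $M$ has a connected embedded minimal hypersurface of index at most one and area at most $\W(M,g)$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:generic}, applied to a constant family, gives $(\W(M,g)+2)$-regular metrics $g_j\to g$. We have $\W(M,g_j)\to\W(M,g)$, and $\mathcal L(g_j)\ne\emptyset$ for large $j$. So the statement holds for these $g_j$. It passes to the limit by \cite{Sh}.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

\subsection{Closed Manifolds}

\begin{proposition}\label{prop:flow}
Let $(M^3,g)$ be closed, with $H_2(M;\Z_2)=0$ and $Y=Y(M,[g])>0$. Put $\beta=24\pi$ if $(M,g)$ is conformal to the round sphere, and $\beta=32\pi$ otherwise. Then
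\[
\W(M,g)\le\frac{\beta}{Y}\vol(M,g)^{2/3}.
\]
If equality holds, then $g$ attains the infimum which defines $Y$.
\end{proposition}

\begin{proof}
In dimension three, the normalized Yamabe flow exists for all time and converges, for every initial metric. This is due to Ye \cite{Ye} in the conformally flat case and to Brendle \cite{Br} in general. As $Y>0$, the average scalar curvature along this flow has a positive lower bound. Undoing the normalization, we get a solution of
\[
\partial_tg_t=-R_{g_t}g_t,\qquad g_0=g,
\]
on a finite interval $[0,T)$, such that $g_t\le\lambda_t^2g$ with $\lambda_t\to0$ as $t\to T$. Thus $\vol(M,g_t)\to0$, and $\W(M,g_t)\to0$ by Proposition \ref{prop:basic}(2). Moreover
\[
\frac{d}{dt}\vol(M,g_t)^{2/3}=-\vol(M,g_t)^{-1/3}\int_MR_{g_t}\,dv_{g_t}\le-Y .
\]
So $T\le\vol(M,g)^{2/3}/Y$, and equality forces $g$ to attain $Y$. It remains to show that $\W(M,g)\le\beta T$.

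Fix $T'<T$, $\epsilon>0$ and $L>\max_{[0,T']}\W(M,g_t)+2$. By Lemma \ref{lem:generic}, choose $h$ so that $\hat g_t=e^{2h}g_t$ is $L$-regular for almost every $t\in[0,T']$. We take $h$ so small that, on $[0,T']$,
\[
\W(M,\hat g_t)+1<L,\qquad|R_{\hat g_t}-R_{g_t}|<\epsilon/L .
\]
We have $\partial_t\hat g_t=-R_{g_t}\hat g_t$. So the area element of any surface has logarithmic derivative $-R_{g_t}$.

Let $V\in\mathcal L(\hat g_t)$. By Lemma \ref{lem:scalar}, the integral of $R_{\hat g_t}$ over $V$ is at most $\beta$ if $V$ is a single surface. It is at most $16\pi<\beta$ if $V$ is a sum of two stable surfaces. Hence, at time $t$,
\[
\dot\M(V)=-\int R_{g_t}\,d\|V\|>-\beta-\epsilon .
\]
The function $t\mapsto\W(M,\hat g_t)$ is Lipschitz. By Theorem \ref{thm:variation}, its derivative is at least $-\beta-\epsilon$ almost everywhere. Therefore
\[
\W(M,\hat g_0)\le\W(M,\hat g_{T'})+(\beta+\epsilon)T' .
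\]
Let $h\to0$ and $\epsilon\to0$, and then let $T'\to T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:yamabe}]
Theorem \ref{thm:yamabe} follows from Corollary \ref{cor:index} and Proposition \ref{prop:flow}. The round conformal class on $S^3$ has $Y=6(2\pi^2)^{2/3}$, and only metrics of constant curvature attain this value \cite{Ob}. So in this class
\begin{equation}\label{eq:sharp}
\W(S^3,g)\le\frac{24\pi}{6(2\pi^2)^{2/3}}\vol(S^3,g)^{2/3}=\Big(\frac{16}{\pi}\Big)^{1/3}\vol(S^3,g)^{2/3},
\end{equation}
and the inequality is strict unless $g$ has constant curvature. Corollary \ref{cor:index} now gives Theorem \ref{thm:main}.
\end{proof}

\subsection{Manifolds with Boundary}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Regard $M$ as a domain in $S^3$. Extend its conformal factor to obtain metrics $g_j$ in the round conformal class, with $g_j=g$ on $M$ and $\vol(S^3\setminus M,g_j)\to0$. By Proposition \ref{prop:basic}(3) and \eqref{eq:sharp},
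\[
\W(M,g)\le\liminf_{j\to\infty}\W(S^3,g_j)\le\Big(\frac{16}{\pi}\Big)^{1/3}\vol(M,g)^{2/3}.
\]
Theorem \ref{thm:existence} provides the surface.

To see that the constant is sharp, let $M_r=S^3\setminus B_r(p)$ with the round metric. Then $\vol(M_r)\to2\pi^2$ as $r\to0$. So it suffices to show that free boundary minimal surfaces $\Sigma_r\subset M_r$ of area at most $4\pi$ have area tending to $4\pi$.

Let $d=\dist(\cdot,p)$. The field $\sin d\,\nabla d$ has divergence $2\cos d$ on every plane, and the outward conormal of $\Sigma_r$ is $-\nabla d$. Hence $\int_{\Sigma_r}\cos d\le0$, and $\Sigma_r$ meets $\{d\ge\pi/2\}$. Put $I(s)=\int_{\Sigma_r\cap\{d<s\}}\cos d$. For almost every $s\in(r,\pi/2)$,
\[
2I(s)+\sin r\,\operatorname{Length}(\partial\Sigma_r)=\sin s\int_{\Sigma_r\cap\{d=s\}}|\nabla^{\Sigma_r}d|\le I'(s)\tan s .
\]
So $I(s)/\sin^2s$ is nondecreasing, and $I(s)\le4\pi\sin^2s$. Integrating the same inequality over $(r,2r)$ gives $\operatorname{Length}(\partial\Sigma_r)\le Cr$.

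By Allard's compactness theorem, every sequence of such surfaces with $r\to0$ subconverges to a stationary integral varifold in $S^3$. The limit is nonzero, by the monotonicity formula at a point of $\Sigma_r\cap\{d\ge\pi/2\}$. Its mass is then at least $4\pi$, by the monotonicity formula for the cone over it.
\end{proof}

\appendix
\section{The Interpolation Lemma}

The following is a form of the interpolation lemma of Almgren and Pitts \cite{Pi}; see also \cite{LZ}. For sets it has a short proof. Fix a finite atlas of uniformly bi-Lipschitz charts, modeled on a half-space near $\partial M$. A \emph{coordinate box} is a box in one of these charts with edges parallel to the axes, intersected with the half-space in the case of a boundary chart.

\begin{lemma}\label{lem:interpolation}
For every $\delta>0$ there is $\rho=\rho(M,g,\delta)>0$ with the following property. If $\vol(E+F)<\rho$, then there are sets $E=E_0,E_1,\dots,E_k=F$ such that
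\[
P(E_i)\le\max\{P(E),P(F)\}+\delta,\qquad P(E_i+E_{i+1})\le\delta .
\]
Moreover, each $E_i+E_{i+1}$ lies in a coordinate box of volume at most $\delta$, all of whose sub-boxes have perimeter at most $\delta/4$.
\end{lemma}

\begin{proof}
Choose $h>0$ so small that every subset of a coordinate cube of side $2h$ which is convex in the chart has volume at most $\delta$ and perimeter at most $\delta/4$. Cover $M$ by $N$ coordinate cubes of side $h$. By the coarea formula, we can enlarge them to cubes $B_1,\dots,B_N$ of side less than $2h$ with two properties. Their boundaries are null for $\|\partial E\|$ and $\|\partial F\|$. The slices of $E+F$ by these boundaries have total area at most $CN\rho/h$. Choose $\rho$ so that $CN\rho/h\le\delta/2$.

Put $Q_i=B_i\setminus\bigcup_{l<i}B_l$. For $I\subset\{1,\dots,N\}$, let $E_I$ equal $F$ on $\bigcup_{i\in I}Q_i$ and $E$ elsewhere. Then
\[
P(E_I)\le P(E)+\sum_{i\in I}\big(\|\partial F\|(Q_i)-\|\partial E\|(Q_i)\big)+\delta/2 .
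\]
Add the indices to $I$ one at a time, beginning with those whose term in the sum is negative. This leads from $E$ to $F$ through sets of perimeter at most $\max\{P(E),P(F)\}+\delta/2$.

Two consecutive sets $G,G'$ of this sequence agree outside one of the cubes, say $B$. We join each of them to $G\setminus B=G'\setminus B$ by small steps. At most countably many hyperplanes of the chart have positive $\|\partial G\|$-measure. So there is a nonconstant linear function $\ell$ all of whose level sets are null for this measure. Put $G_s=G\setminus(B\cap\{\ell<s\})$. Then $P(G_s)\le P(G)+\delta/4$, and for $s<s'$,
\[
P(G_s+G_{s'})\le\|\partial G\|\big(B\cap\{s\le\ell\le s'\}\big)+\delta/4 .
\]
A fine enough subdivision of the range of $\ell$ gives the required steps from $G$ to $G\setminus B$. We treat $G'$ in the same way and concatenate.
\end{proof}

\end{document}
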